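\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[teo]{Definition}
\newtheorem{Remark}[teo]{Remark}
\numberwithin{equation}{section}

\renewcommand{\H}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\bM}{\mathbf M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\ban}[1]{\langle #1\rangle}
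\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Exc}{Exc}

\begin{document}

\title[Area-minimizing submanifolds in Heisenberg groups]
{Regularity of area-minimizing submanifolds of low codimension in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an integer rectifiable current of codimension $k<n$ that minimizes the spherical measure in the Heisenberg group $\H^n$ is a smooth submanifold on an open dense subset of its support, and we solve the corresponding Plateau problem. The regularity theorem fails for $k=n$. The main tools are a strict calibration of vertical subgroups by Rumin forms, an isoperimetric inequality, and an interpolation between intrinsic Lipschitz graphs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of classical Geometric Measure Theory has been carried over to stratified groups, and the Heisenberg group $\H^n$ is the setting where surfaces of higher codimension are best understood. In codimension $1\le k\le n$, Franchi, Serapioni and Serra Cassano \cite{FSSC} introduced the $\H$-regular surfaces and showed that they define currents in duality with Rumin's complex. These surfaces may be fractals from the Euclidean viewpoint, \cite{KS}. Their Hausdorff dimension is
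\[
s=2n+2-k,
\]
and their spherical measure $\cS^s$ is given by the area formula of Corni and Magnani \cite{CM}, which Vittone \cite{Vit} extended to intrinsic Lipschitz graphs.

The subject of this paper is the surfaces that minimize this area. We show that in every codimension $k<n$ they exist, and that they are smooth in the classical sense on an open dense set.

We use the Cygan--Kor\'anyi distance and set $\sigma=\beta\,\cS^s$, where $\beta$ is its spherical factor. An integer rectifiable current $T$ is given by an $\H$-rectifiable set $E$, a horizontal unit normal $\nu$ and a positive integer multiplicity $m$ (Definition~\ref{d:rect}). Its mass measure is $\|T\|=m\,\sigma\res E$. A point of $\spt T$ is \emph{regular} if, near that point, $T$ is an integer multiple of an oriented $C^\infty$ submanifold without characteristic points. Minimizing currents are introduced in Definition~\ref{d:min}. Our main result is the following.

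\begin{teo}[Partial regularity]\label{t:partial}
Let $1\le k<n$ and let $T$ be an integer rectifiable current of codimension $k$ that is minimizing in an open set $\Omega\subset\H^n$. Then the regular points form a relatively open and dense subset of $\spt T\cap\Omega$, which contains $\|T\|$-almost every point of $\Omega$ of multiplicity one.
\end{teo}

It is a consequence of a local criterion.

\begin{teo}[$\ep$-regularity]\label{t:eps}
Let $1\le k<n$ and let $\ell$ be a positive integer. There is $\ep=\ep(n,k,\ell)>0$ with the following property. Let $T$ be an integer rectifiable current of codimension $k$ that is minimizing in $B(p,r)$, with $p\in\spt T$ and $m\ge\ell$ almost everywhere in $B(p,r)$. Assume that, for some unit simple horizontal $k$-covector $\xi$,
\[
\|T\|(B(p,r))\le(\ell+\ep)\beta r^s,\qquad \int_{B(p,r)}|\nu-\xi|^2\,d\|T\|\le\ep r^s .
\]
Then every point of $\spt T\cap B(p,r/2)$ is regular, with multiplicity $\ell$.
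\end{teo}

In particular, minimizing $\H$-regular surfaces of codimension $k<n$ are smooth (Corollary~\ref{c:Hreg}). The range of codimensions is optimal, since both theorems fail for $k=n$ (Proposition~\ref{p:sharp}). The next theorem provides minimizers.

\begin{teo}[Plateau problem]\label{t:plateau}
Let $1\le k<n$ and let $T_0$ be an integer rectifiable current of codimension $k$ and finite mass, such that $K=\spt\partial T_0$ is compact and $\cS^s(K)=0$. Among the integer rectifiable currents with boundary $\partial T_0$ there is one, $T$, of least mass. Its support is compact, and its regular points are dense in $\spt T\setminus K$.
\end{teo}

Every smooth closed oriented submanifold of dimension $2n-k$ is such a boundary. Theorem~\ref{t:partial} is the counterpart of the classical theorem for elliptic integrands, \cite{Alm}, \cite[5.3]{Fed}. As in that theorem, we obtain no bound on the measure of the singular points of higher multiplicity.

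The central technical result is the excess decay of Theorem~\ref{t:decay}. Its general plan, Lipschitz approximation followed by blow-up, comes from \cite{DG}, \cite{Alm}, \cite{Bom}, \cite{SS}. Strong convergence is obtained by gluing in a thin annulus, as in \cite{Luc}. Three steps need different arguments in $\H^n$.

First, the volume form of a vertical subgroup is in general not a Rumin form when $k\ge2$, so the Euclidean proof that planes minimize area is not available. Lemma~\ref{l:calib} constructs a calibration that is a Rumin form and that controls the tilt of the normal when $k<n$. Second, Euclidean cones cannot be used to close the gaps between surfaces, since their mass is not controlled by the mass of their boundary. We use instead an isoperimetric inequality (Theorem~\ref{t:iso}), proved by counting intersections with horizontal chains. Its proof combines the averaging argument of Federer and Fleming \cite{FF} with the multiscale fillings of Gromov \cite{Gro} and Young \cite{You13}, \cite{You16}. Third, intrinsic Lipschitz functions do not form a linear space, so a competitor cannot be built by interpolating parametrizations. We interpolate defining functions, which we construct from a Poincar\'e inequality on the graph (Lemma~\ref{l:poincare}). The excess is measured from graphs of polynomials of any degree, in the manner of Campanato \cite{Cam}. This gives smoothness without ever writing the minimal surface system for the minimizer itself.

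Concerning earlier work, in codimension one the Lipschitz approximation and the height estimate for perimeter minimizers are due to Monti, Stefani and Vittone, \cite{Mon14}, \cite{MS}, \cite{MV}, and their blow-ups are studied in \cite{Mon15}. Capogna, Citti and Manfredini \cite{CCM} proved the smoothness of Euclidean Lipschitz vanishing viscosity minimal graphs for $n>1$. Minimizers of low regularity in $\H^1$ appear in \cite{Pau}, \cite{CHY}, \cite{Rit}. For Legendrian currents, which are classical integral currents, existence and partial regularity were proved by Orriols \cite{Orr}. For currents of low codimension we refer to \cite{Can} for slicing, to \cite{JP} for the compactness of normal currents, to \cite{DJNV} for Stokes' theorem and to \cite{FP} for a comparison with other theories. We know of no earlier regularity theorem for minimizers of codimension $2\le k<n$. Besides the area formula of \cite{CM}, our proofs rely on Vittone's Rademacher and Lusin theorems and on the Lipschitz extension theorem of Wenger and Young \cite{WY}.

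\section{Definitions and preliminary results}

\subsection{Coordinates and metric structure}

We write $\H^n=H_1\oplus H_2$, where $H_1=\mathbb C^n$ carries its scalar product and the form $\omega=\sum dx_i\wedge dy_i$, and $H_2=\R Z$. The product is $pq=p+q+\frac12\omega(p,q)Z$ and the dilations are $\delta_r(z,t)=(rz,r^2t)$. Vectors and covectors are identified with left invariant fields and forms. Thus $H_1$ is spanned by $\partial_{x_i}-\frac12y_i\partial_t$ and $\partial_{y_i}+\frac12x_i\partial_t$, and the contact form $\theta$ satisfies $d\theta=-\omega$. The restriction of $df$ to $H_1$ is $d_Hf$. The distance is $d(p,q)=\|p^{-1}q\|$, where $\|(z,t)\|=(|z|^4+16t^2)^{1/4}$. Its open balls $B(p,r)$ are convex, and $B_r=B(0,r)$.

A \emph{horizontal subgroup} is an isotropic subspace of $H_1$. A simple $h$-vector spanning such a subspace is called \emph{isotropic}. For $h\le n$ we consider the space of horizontal $h$-covectors modulo $\omega$,
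\[
R^h=\Lambda^hH_1/(\omega\wedge\Lambda^{h-2}H_1),
\]
and denote the class of $\xi$ by $[\xi]$. The dual of $R^h$ is the space of \emph{primitive} $h$-vectors. It is irreducible under the symplectic group, hence it is spanned by the isotropic $h$-vectors.

\subsection{Factorizations, graphs and area}

Let $k\le n$. A \emph{vertical subgroup} $\W=W_1\oplus H_2$ of codimension $k$ has a complementary horizontal subgroup $\V$, \cite{FSSC}. We write $p=\pi(p)v(p)$ with $\pi(p)\in\W$ and $v(p)\in\V$. The map $v$ is a linear homomorphism. Given a $k$-vector $V$ spanning $\V$, let $dv$ be the Lebesgue measure of $\V$ for which $V$ has unit volume, and let $dw$ be the Haar measure of $\W$ such that $dp=dw\,dv$. The maps $w\mapsto\pi(pw)$ are affine and preserve $dw$, so
\begin{equation}\label{e:proj}
|\pi(B(p,r))|=c\,r^s .
\end{equation}
The \emph{intrinsic graph} of a $\V$-valued map $\phi$ on a subset of $\W$ is the image of $\Phi(w)=w\phi(w)$.

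An \emph{$\H$-regular surface} $\Sigma$ is locally the zero set of a continuous map $f$ into $\R^k$ with $d_Hf$ continuous and $d_Hf_1\wedge\dots\wedge d_Hf_k\ne0$. The normalization $\nu$ of this covector is its \emph{normal}. Where $\nu(V)\neq0$, the surface is locally an intrinsic graph, \cite{FSSC}. Let $\beta$ be the Euclidean area of $\W\cap B_1$, which does not depend on $\W$, and normalize $\cS^s$ by giving a ball of radius $r$ the size $r^s$. For such a graph the area formula \cite[Theorem~1.3]{CM} reads
\begin{equation}\label{e:area}
|\nu(V)|\,\sigma\res\Sigma=\Phi_\sharp dw .
\end{equation}
A Borel set $E$ is \emph{rectifiable} if $\sigma$-almost all of it is covered by countably many $\H$-regular surfaces. Its normal is defined almost everywhere, up to sign. The measure $\sigma\res\Sigma$ has density $\beta$ at each point of $\Sigma$, see \cite{CM}, \cite{JNV}. Hence, for $f$ locally integrable on $E$,
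\begin{equation}\label{e:density}
\lim_{r\to0}r^{-s}\int_{E\cap B(p,r)}f\,d\sigma=\beta f(p)\qquad\text{for $\sigma$-a.e. }p\in E .
\end{equation}

\begin{deff}
For $0<\lambda\le1/2$, a \emph{$\lambda$-graph} is the intrinsic graph $G$ of a map $\phi:\W\to\V$ such that $v|_G$ is $\lambda$-Lipschitz. We set $\fm=\Phi_\sharp dw$ and $\lambda_0=1/(2\sqrt k)$.
\end{deff}

If $f:\H^n\to\V$ is $\lambda$-Lipschitz, then $\{v=f\}$ is a $\lambda$-graph, by the contraction principle on each coset $w\V$. By McShane's extension, a set on which $v$ is $\lambda/\sqrt k$-Lipschitz is therefore contained in a $\lambda$-graph, on which $\sup|v|$ is at most $\sqrt k$ times larger. Small pieces of an $\H$-regular surface are such sets, if $\W$ is a tangent subgroup of the piece. For a $\lambda$-graph $G$, $p\in G$ and $z\in\V$ we have
\begin{equation}\label{e:ahlfors}
\dist(pz,G)\ge c|z|,\qquad c\,r^s\le\fm(B(p,r))\le Cr^s,
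\end{equation}
with constants depending only on the factorization. Indeed $|z|\le Cd(pz,p')+\lambda(d(pz,p')+|z|)$ for all $p'\in G$, which gives the first inequality. It follows that $\pi(B(p,cr))\subset\pi(G\cap B(p,r))$, and \eqref{e:proj} gives the others.

A $\lambda$-graph is intrinsic Lipschitz, so the following theorem applies.

\begin{teo}[{\cite[Theorems 1.1 and 1.2]{Vit}}]\label{t:vit}
A $\lambda$-graph is rectifiable. At almost every point its blow-ups converge to the vertical subgroup determined by its normal.
\end{teo}

At $\Phi(w)$ this subgroup is $\{X+AX:X\in W_1\}\oplus H_2$ for a linear map $A=A_\phi(w):W_1\to\V$ with $|A|\le C\lambda$, the \emph{intrinsic gradient} of $\phi$. Let $v^i$ and $A^i$ be the components of $v$ and $A$ in a basis of $\V$ whose exterior product is $V$, and extend $A^i$ by zero on $\V$. The normal of $G$ is the normalization of
\[
\hat\nu(A)=(v^1-A^1)\wedge\dots\wedge(v^k-A^k),
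\]
and \eqref{e:area} gives $\sigma\res G=|\hat\nu(A)|\,\fm$.

\subsection{Currents}

For $1\le h\le n$, a \emph{current of codimension $h$} is a distribution with values in $R^h$. Equivalently, it is an $h$-form with distributional coefficients, modulo the ideal generated by $\theta$ and $d\theta$. It acts by $T(\alpha)=\int T\wedge\alpha$ on the \emph{test forms}, which are the smooth compactly supported $(2n+1-h)$-forms with $\theta\wedge\alpha=d\theta\wedge\alpha=0$. These are the Heisenberg currents of \cite{FSSC}, \cite{Vit}. Up to a sign, the boundary is Rumin's differential $d_c$, \cite{Rum}. For $h<n$ it is the operator induced by $d$. We call $T$ a \emph{cycle in $\Omega$} if $d_cT=0$ in $\Omega$.

We give $R^h$ the norm
\[
\|\tau\|=\sup\{\tau(\Theta):\Theta\text{ primitive},\ \nu(\Theta)\le1\text{ for all unit simple }\nu\in\Lambda^hH_1\}.
\]
A current of locally finite mass is a measure $T=\tau\mu$ with $\|\tau\|=1$. We write $\|T\|=\mu$ and $\bM(T)=\mu(\H^n)$. In codimension $k$, the rescaled current $T_{p,r}$ is $r^{-s}$ times the image of this measure under $q\mapsto\delta_{1/r}(p^{-1}q)$.

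\begin{deff}\label{d:rect}
A current of codimension $k$ is \emph{integer rectifiable} if $T=m[\nu]\,\sigma\res E$, where $E$ is rectifiable, $\nu$ is a Borel choice of its normal, and $m$ is locally integrable with positive integer values. For a $\lambda$-graph we set $\cur G=[\hat\nu(A)]\,\fm$.
\end{deff}

We shall see in Lemma~\ref{l:calib} that $\|[\nu]\|=1$, so that $\|T\|=m\,\sigma\res E$. By \eqref{e:area}, classical integration on an oriented $C^1$ submanifold induces the current $[\nu]\sigma$ on its noncharacteristic part, see also \cite{Vit}. The characteristic points give no contribution, since test forms are multiples of $\theta$. Thus smooth singular chains induce integer rectifiable currents.

We record three facts. A compactly supported cycle $\tau\mu$ satisfies
\begin{equation}\label{e:null}
\int\tau\,d\mu=0,
\end{equation}
because the left invariant forms with $\theta\wedge\alpha=d\theta\wedge\alpha=0$ are closed, hence exact in Rumin's complex. Next, if $k<n$ and $T=\tau\mu$ is a cycle in $\Omega$, then $d_c(\Psi T)=d_H\Psi\wedge T$ for $\Psi\in C_c^\infty(\Omega)$. For a primitive $(k+1)$-vector $\Pi$, define $\Pi\res\tau\in H_1$ by $\zeta(\Pi\res\tau)=(\zeta\wedge\tau)(\Pi)$ for all $\zeta\in\Lambda^1H_1$. Then
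\begin{equation}\label{e:div}
\int d_H\Psi(\Pi\res\tau)\,d\mu=0\qquad\text{for all }\Psi\in C^\infty_c(\Omega).
\end{equation}
Finally, let $\varrho$ be Lipschitz, and assume that the sets $U_t=\{p\in\Omega:\varrho(p)<t\}$ meet $\spt T$ in relatively compact subsets of $\Omega$. Taking for $\Psi$ cut-off functions of $\varrho$, we obtain the slicing inequality
\begin{equation}\label{e:slice}
\bM\big(d_c(T\res U_t)\big)\le C\,\mathrm{Lip}(\varrho)\,\frac{d}{dt}\mu(U_t)\qquad\text{for a.e. }t .
\end{equation}

\begin{deff}\label{d:min}
A current $T$ of locally finite mass is \emph{minimizing in $\Omega$} if it is a cycle in $\Omega$ and $\bM(T\res E)\le\bM(R)$ whenever $E\Subset\Omega$ is a Borel set and $R$ is an integer rectifiable current with compact support in $\Omega$ and $d_cR=d_c(T\res E)$.
\end{deff}

\subsection{Two algebraic lemmas}

The inequality \eqref{e:wirt} below is a variant of Wirtinger's inequality from the theory of calibrations, see \cite{DHM}. Products of differences of $2$-covectors also appear in the basis of Rumin's spaces given in \cite{Vit}.

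\begin{lem}[Strict calibration]\label{l:calib}
Let $k\le n$ and let $\xi\in\Lambda^kH_1$ be unit and simple. Then $\|[\xi]\|=1$. If $k<n$, there is a primitive $k$-vector $\Theta$ with $\xi(\Theta)=1$ and
\[
\nu(\Theta)\le1-\frac{|\nu-\xi|^2}{k+2}\qquad\text{for every unit simple }\nu\in\Lambda^kH_1 .
\]
\end{lem}

\begin{proof}
We identify vectors with covectors. Let $\zeta_1,\dots,\zeta_a$ be unit simple $2$-vectors spanning mutually orthogonal planes, and let $\zeta_I$ run over the products of $q$ of them. We claim that every simple $2q$-vector $\nu$ satisfies
\begin{equation}\label{e:wirt}
\sum_I|\ban{\nu,\zeta_I}|\le|\nu| .
\end{equation}
We use induction on $a$, the cases $a=0$ and $q=0$ being trivial. Let $\nu=u_1\wedge\dots\wedge u_{2q}$, where the $u_i$ are orthonormal and $u_3,\dots,u_{2q}$ are orthogonal to the plane of $\zeta_1$. Let $u_i'$ be the projection of $u_i$ on this plane and $u_i''=u_i-u_i'$. In the terms with $1\in I$ we may replace $u_1,u_2$ by $u_1',u_2'$, and in the others by $u_1'',u_2''$. By induction the sum is at most $|u_1'||u_2'|+|u_1''||u_2''|\le1$. This proves \eqref{e:wirt}. If $e$ is a unit vector orthogonal to all the planes, contraction with $e$ gives the same inequality for the products $\zeta_I\wedge e$.

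Let $q=\lfloor k/2\rfloor$. The normal form of $\omega$ on the span of $\xi$ gives $\xi=\xi_1\wedge\dots\wedge\xi_q\wedge e$, where the $\xi_i$ are unit simple $2$-vectors and the unit vector $e$ is present only for odd $k$. Different factors are orthogonal both for the scalar product and for $\omega$, so their complex spans are orthogonal. Since $k\le n$, we can choose complex $2$-planes $E_i\supset\xi_i$ that are orthogonal to each other and to $e$. Let $\eta_i$ be the Hodge dual of $\xi_i$ in $E_i$. As $\omega|_{E_i}$ is self-dual, $\xi_i-\eta_i$ is primitive. A product of primitive vectors lying in orthogonal complex subspaces is primitive, hence so is
\[
\Theta_0=(\xi_1-\eta_1)\wedge\dots\wedge(\xi_q-\eta_q)\wedge e .
\]
We have $\xi(\Theta_0)=1$, and $\nu(\Theta_0)\le1$ for unit simple $\nu$ by \eqref{e:wirt}. Thus $\|[\xi]\|=1$.

If $k<n$, there is a complex line orthogonal to $e$ and to all the $E_i$. Let $\eta_0$ be its unit $2$-vector, with $\omega(\eta_0)=1$. For $1\le i\le q$, replacing $\eta_i$ by $\omega(\xi_i)\eta_0$ in $\Theta_0$ gives a primitive vector $\Theta_i$. Let $\Theta$ be the average of $\Theta_0,\dots,\Theta_q$, and expand it in products of the $\xi_i$ and $\eta_i$. The coefficient of $\xi$ is $1$. Any other product contains some $\eta_i$ with $0\le i\le q$, so it is absent from $\Theta_i$, and its coefficient has modulus at most $q/(q+1)$. With $x=\ban{\nu,\xi}$, inequality \eqref{e:wirt} yields
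\[
1-\nu(\Theta)\ge1-x-\frac q{q+1}(1-|x|)\ge\frac{1-x}{q+1}=\frac{|\nu-\xi|^2}{2q+2}.\qedhere
\]
\end{proof}

From now on $k<n$, except in Proposition~\ref{p:sharp}. A subspace $W_1\subset H_1$ of codimension $k$ is then not isotropic, so $Z$ is a commutator of two of its elements.

\begin{lem}\label{l:const}
Let $\tau\in R^k$, and let $V$ span a horizontal subgroup $\V$, with $\tau(V)\ne0$. There is a complement $W_1$ of $\V$ in $H_1$ whose elements are all of the form $\Pi\res\tau$. If $\tau=[\xi]$ with $\xi$ simple, then $W_1=\ker\xi$. If $\mu$ is a Radon measure and $\tau\mu$ is a cycle in a ball, then in that ball $\mu=dw\otimes\kappa$ with respect to the factorization $(W_1\oplus H_2)\V$, for some measure $\kappa$ on $\V$.
\end{lem}

\begin{proof}
We have to show that a covector $\zeta$ vanishing on $\V$ and on all the vectors $\Pi\res\tau$ is zero. Let $\V^\omega$ be the symplectic orthogonal of $\V$. For $X\in\V^\omega$ the vector $X\wedge V$ is primitive, so $0=(\zeta\wedge\tau)(X\wedge V)=\zeta(X)\tau(V)$. Hence $\zeta=\omega(z,\cdot)$ for some $z\in\V$. Suppose $z\ne0$. Complete it to a basis $z,v_2,\dots,v_k$ of $\V$ and choose $X\in\V^\omega\setminus\V$, which is possible as $k<n$. For small $t\ne0$, the vectors $z+tX,v_2,\dots,v_k$ span a horizontal subgroup $\V'$ on which $\zeta$ vanishes and $\tau$ does not. The same argument gives $z\in\V'$, which is false.

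If $\xi$ is simple, then $\Pi\res[\xi]\in\ker\xi$, whence $W_1=\ker\xi$. For the last assertion, \eqref{e:div} gives $X\mu=0$ for $X\in W_1$, and therefore $Z\mu=0$. So the Euclidean derivatives of $\mu$ along $W_1\oplus H_2$ vanish, and we conclude by the convexity of the ball.
\end{proof}

\section{Intersection numbers and the isoperimetric inequality}

This section provides the fillings used to compare a minimizer with other currents. We need the following extension theorem.

\begin{teo}[{\cite{WY}}]\label{t:WY}
If $h\le n$, every $L$-Lipschitz map from a subset of $\R^h$ to $(\H^n,d)$ extends to a $CL$-Lipschitz map on $\R^h$, where $C=C(n)$.
\end{teo}

\subsection{Intersection numbers}

A \emph{horizontal $h$-chain} $\Gamma$ is a finite integer combination of Lipschitz maps $\gamma:Q\to(\H^n,d)$, where $Q\subset\R^h$ is a cube or a simplex. In the left invariant frame, $\vec\gamma=\partial_1\gamma\wedge\dots\wedge\partial_h\gamma$ is almost everywhere isotropic or zero, since $\gamma^*\theta=0$ and $\gamma^*d\theta=0$. For $T=\tau\mu$ of codimension $h$ we define a measure $I_\gamma T$ on $\H^n$ by
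\[
\int\psi\,dI_\gamma T=\int_Q\int\psi(p\,\gamma(x)^{-1})\,\tau(p)(\vec\gamma(x))\,d\mu(p)\,dx,
\]
and extend the definition to chains by linearity. Absolutely continuous measures are identified with their densities. If $T$ is smooth, then $I_\Gamma T(g)=\int_{g\Gamma}T$. Mollification by averaging left translates commutes with $d_c$ and with $I_\Gamma$. Hence, for $T$ and $d_cT$ of locally finite mass where they appear,
\begin{equation}\label{e:I}
I_{a\Gamma}T(g)=I_\Gamma T(ga),\qquad I_\Gamma d_cT=I_{\partial\Gamma}T,\qquad |I_\Gamma T|(\H^n)\le C\,\mathrm{vol}(\Gamma)\,\bM(T).
\end{equation}
The last estimate localizes in the obvious way.

A smooth cycle of codimension $k<n$ is represented by a closed form with the same support, \cite{Rum}. Stokes' theorem and mollification give the following \emph{homotopy invariance}. Let $T$ be a cycle in $\Omega$, and let $\Gamma+\Gamma'$ be the boundary of a Euclidean Lipschitz chain $Y$, with $\Gamma$ horizontal. Then $I_\Gamma T=0$ on the open set of those $g$ for which $gY\subset\Omega$ and $g\Gamma'\cap\spt T=\emptyset$.

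\begin{lem}\label{l:compact}
Let $T_j\rightharpoonup T$ be currents of codimension $k$ with locally uniformly bounded masses that are cycles in $\Omega$. For every horizontal $k$-chain $\Gamma$, we have $I_\Gamma T_j\to I_\Gamma T$ in $L^1_{\rm loc}(\{g:g\Gamma\subset\Omega\})$.
\end{lem}

\begin{proof}
Let $\Gamma=\gamma$ be defined on a cube $Q$ centered at $0$. For $a\neq0$ close to $0$ set $\epsilon=\max_Qd(a\gamma,\gamma)$, which tends to $0$ with $a$. The map given by $x\mapsto\gamma(x)$ and $(1+\epsilon)x\mapsto a\gamma(x)$, for $x\in\partial Q$, has Lipschitz constant bounded independently of $a$. Its extension to the shell $(1+\epsilon)Q\setminus Q$ is a horizontal chain $\Gamma_a$ of volume at most $C\epsilon$. The cycle $a\gamma-\gamma-\Gamma_a$ bounds a Euclidean chain in a small neighborhood of $\gamma(Q)$. Thus, on compact subsets of the given open set,
\[
I_\gamma T_j(\,\cdot\,a)-I_\gamma T_j=I_{\Gamma_a}T_j
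\]
has total variation at most $C\epsilon$, uniformly in $j$. By the Kolmogorov--Riesz criterion, the measures $I_\gamma T_j$ are absolutely continuous and relatively compact in $L^1_{\rm loc}$. They converge weakly to $I_\gamma T$.
\end{proof}

\begin{deff}
We denote by $\cI$ the group of currents $T$ of codimension $k$ and locally finite mass such that $I_\Gamma T$ is an integer valued function for every horizontal $k$-chain $\Gamma$.
\end{deff}

The use of zero-dimensional slices to detect integer rectifiability goes back to \cite{Whi} and \cite{AK}.

\begin{lem}\label{l:slices}
Let $T=\tau\mu\in\cI$.
\begin{enumerate}
\item For every Borel set $E$ we have $T\res E\in\cI$.
\item For every factorization $\W\V$ we have $\tau(V)\mu=\int_\W\delta_w\otimes T_w\,dw$, where $T_w$ is a locally finite integer combination of Dirac masses on $\V$. Moreover $I_QT(wz)=T_w(z+Q)$ for every cube $Q\subset\V$ and a.e.\ $wz$, and $\mu\ll\cS^s$.
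\item If $\mu$ is concentrated on a rectifiable set, then $T$ is integer rectifiable.
\end{enumerate}
\end{lem}

\begin{proof}
Given $\gamma:Q\to\H^n$, let $\Xi$ be the image of $\tau(p)(\vec\gamma(x))\,d\mu(p)\,dx$ under $(p,x)\mapsto(p\gamma(x)^{-1},x)$. For each dyadic subcube $Q'$, the measure $\Xi(\,\cdot\times Q')=I_{\gamma|Q'}T$ is an integer valued function. Hence $\Xi=\int\delta_g\otimes\Xi_g\,dg$, where $\Xi_g$ is a finite signed measure that is an integer on every dyadic subcube. Such a measure is a finite integer combination of Dirac masses. Since $I_\gamma(T\res E)(g)=\Xi_g(\{x:g\gamma(x)\in E\})$, we get (1).

Taking for $\gamma$ the inclusion of a cube of $\V$ and applying Fubini's theorem, we get the two formulas in (2). By \eqref{e:proj}, $\pi$ maps $\cS^s$-null sets to null sets, so $|\tau(V)|\mu\ll\cS^s$. Finitely many isotropic vectors $V$ span the dual of $R^k$, therefore $\mu\ll\cS^s$.

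For (3), let $\Sigma$ be an $\H$-regular surface with normal $\nu$, and write $T\res\Sigma=\zeta\,\sigma\res\Sigma$. By (2) and \eqref{e:area}, $\zeta(V)/\nu(V)$ is an integer almost everywhere on $\{\nu(V)\ne0\}$. At almost every point this holds for a countable dense set of isotropic $V$. By continuity there is an integer $m$ such that $\zeta-m[\nu]$ vanishes on a nonempty open set of unit isotropic vectors. These form one orbit of the connected group $U(n)$, so by analyticity it vanishes on all of them. Thus $\zeta=m[\nu]$.
\end{proof}

\begin{lem}\label{l:graphs}
If $G$ is a $\lambda_0$-graph, then $\cur G$ is a cycle. Every integer rectifiable current belongs to $\cI$.
\end{lem}

\begin{proof}
The first assertion is in \cite{Vit}, and also follows from the argument below. If $G$ is a smooth $\frac12$-graph, then $\cur G$ is a cycle. The map $(p,x)\mapsto p\gamma(x)^{-1}$ on $G\times Q$ pulls the volume form back to $\pm\nu(p)(\vec\gamma(x))\,d\sigma\,dx$, so $\cur G\in\cI$ by the Euclidean area formula.

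A $\lambda_0$-graph has the form $G=\{v=f\}$ with $f$ a $\frac12$-Lipschitz map. Mollifying $f$, we obtain smooth $\frac12$-graphs $G_i$ with $\phi_i\to\phi$ locally uniformly. A subsequence of $\cur{G_i}$ converges to a cycle $\tau\mu$ supported on $G$, with $\tau(V)\mu=\fm$. It belongs to $\cI$ by Lemma~\ref{l:compact}, so it is integer rectifiable by Lemma~\ref{l:slices}(3), and hence it equals $\cur G$. Finally, an integer rectifiable current is a sum, convergent locally in mass, of integer multiples of Borel restrictions of such currents.
\end{proof}

\subsection{The isoperimetric inequality}

\begin{teo}\label{t:iso}
Let $S=d_cT$, where $T\in\cI$ has compact support, and assume $\bM(S)<\infty$. There is an integer rectifiable current $R$ with $d_cR=S$ and
\[
\bM(R)\le C\,\bM(S)^{s/(s-1)},
\]
which is supported within distance $C\,\bM(S)^{1/(s-1)}$ of $\spt S$. Here $C=C(n)$.
\end{teo}

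\begin{proof}
Fix a lattice $\Lambda\subset\H^n$ with $\delta_2\Lambda\subset\Lambda$, and a smooth triangulation $\cK$ invariant under left translations by $\Lambda$. Then $\cK'=\delta_{1/2}\cK$ is also $\Lambda$-invariant. The simplicial chains of either triangulation form a resolution of $\Z$ by finitely generated free $\Z\Lambda$-modules. By Poincar\'e duality, so do the finitely supported cochains, in reverse order. The augmented complex of horizontal singular chains is exact in degrees less than $n$, since Theorem~\ref{t:WY} allows us to construct cones over simplices by induction on their dimension. The comparison theorem for resolutions gives the following equivariant maps.
\begin{itemize}
\item A chain map $\mathsf h$ from chains of $\cK$ of dimension at most $n$ to horizontal chains, preserving the augmentation. Its rescaled copy for $\cK'$ is $\mathsf h'$.
\item A chain map $\mathsf a$ from chains of $\cK$ to chains of $\cK'$, preserving the augmentation. It induces the identity on the homology of $\Lambda\backslash\H^n$.
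\item A map $\mathsf b$ into horizontal chains with $\mathsf h-\mathsf h'\mathsf a=\partial\mathsf b+\mathsf b\partial$ in degrees less than $n$.
\end{itemize}
For a finitely supported cochain $c$ of $\cK$, let $\mathsf Dc=\sum c(\Delta)\Delta^*$, where $\Delta^*$ is the cell dual to the simplex $\Delta$. Define $\mathsf D'$ in the same way for $\cK'$. Up to the usual signs, $\mathsf D'$ and $\mathsf D\mathsf a^*$ are chain maps into smooth singular chains. They agree on $H_0$, because $\mathsf a$ preserves the fundamental cycle. Hence there is an equivariant chain homotopy $\mathsf e$ between them.

For $r>0$ and almost every $g\in\H^n$ we define finitely supported integer cochains
\[
c_r(\Delta)=I_{\delta_r\mathsf h\Delta}S(g),\qquad c_r'(\Delta)=I_{\delta_r\mathsf h'\Delta}S(g),\qquad b_r(\Delta)=I_{\delta_r\mathsf b\Delta}S(g),
\]
of degrees $k+1$, $k+1$ and $k$. By \eqref{e:I}, $I_\Gamma S=0$ for every horizontal cycle $\Gamma$. So $c_r$ and $c_r'$ are cocycles. Moreover $c_r-\mathsf a^*c'_r$ is the coboundary of $b_r$, since $\mathsf h\Delta-\mathsf h'\mathsf a\Delta-\mathsf b\partial\Delta$ is a cycle for every $(k+1)$-simplex $\Delta$. Let $S_r$ be the current induced by the chain $g\,\delta_r(\mathsf Dc_r)$. Then $S_{r/2}$ is induced by $g\,\delta_r(\mathsf D'c'_r)$, and for suitable signs
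\[
S_{r/2}-S_r=d_cR_r,\qquad R_r=g\,\delta_r(\pm\mathsf ec_r'\pm\mathsf Db_r).
\]
The current $R_r$ is integer rectifiable. By equivariance, it is supported within distance $Cr$ of $\spt S$, and $\bM(R_r)\le Cr^s(\|c'_r\|_{\ell^1}+\|b_r\|_{\ell^1})$.

Fix $r_0>0$, let $r=2^{-i}r_0$, and denote by $\mathbb E$ the average over $g\in\H^n/\delta_{r_0}\Lambda$. For a fixed horizontal $(k+1)$-chain $\Gamma$, \eqref{e:I} gives
\[
\mathbb E\sum_{a\in\Lambda}|I_{\delta_r(a\Gamma)}S|=Cr^{-2n-2}\|I_{\delta_r\Gamma}S\|_{L^1}\le Cr^{1-s}\bM(S).
\]
There are finitely many orbits of simplices, so
\begin{equation}\label{e:mean}
\mathbb E\|c_r\|_{\ell^1}\le C_1r^{1-s}\bM(S),\qquad\mathbb E\,\bM(R_r)\le Cr\,\bM(S).
\end{equation}

\textbf{Claim.} For every test form $\alpha$ we have $\mathbb E|S_r(\alpha)-S(\alpha)|\le C_\alpha r\,\bM(S)$.

The construction and \eqref{e:mean} also make sense with real coefficients. Mollifying $T$ does not increase $\bM(S)$, and the functions $I_\Gamma S$ converge in $L^1$ under mollification. We may therefore assume that $S$ is smooth. By \eqref{e:mean}, it then suffices to prove that $S_r(\alpha)\to S(\alpha)$ for every $g$. Now
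\[
S_r(\alpha)=\sum_\Delta\int_{g\delta_r\mathsf h\Delta}S\ \int_{g\delta_r\Delta^*}\alpha .
\]
The two factors scale as $r^{k+1}$ and $r^{s-1}$, whose product is $r^{2n+2}$. Freezing the coefficients, we obtain Riemann sums for $\int\mathcal B(S(p),\alpha(p))\,dp$, where for left invariant forms
\[
\mathcal B(\tau,\alpha_0)=\frac1{|\Lambda\backslash\H^n|}\sum_{\Delta\in\Lambda\backslash\cK}\int_{\mathsf h\Delta}\tau\int_{\Delta^*}\alpha_0 .
\]
The form $\alpha_0$ and the horizontal representatives of $\tau$ are closed. Among Euclidean Lipschitz chains, $\mathsf h$ is equivariantly chain homotopic to the inclusion. Hence the cochain $\Delta\mapsto\int_{\mathsf h\Delta}\tau$ represents the de Rham class of $\tau$ on $\Lambda\backslash\H^n$. By Poincar\'e duality the sum equals $\int_{\Lambda\backslash\H^n}\tau\wedge\alpha_0$. So the limit is $\int S\wedge\alpha$, and the claim is proved.

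We may assume $S\ne0$, and we choose $r_0$ with $C_1r_0^{1-s}\bM(S)=1/4$. Since $c_{r_0}$ has integer values, it vanishes with probability at least $3/4$. By \eqref{e:mean} and the claim, there is $g$ such that $S_{r_0}=0$, $\sum_i\bM(R_{2^{-i}r_0})\le Cr_0\bM(S)$, and $S_{2^{-i}r_0}(\alpha)\to S(\alpha)$ for a countable dense set of test forms. Then $R=\sum_iR_{2^{-i}r_0}$ has the required properties.
\end{proof}

\begin{cor}\label{c:lower}
If $T\in\cI$ is minimizing in $B(p,r)$ and $p\in\spt T$, then $\|T\|(B(p,r))\ge c\,r^s$, where $c=c(n)>0$.
\end{cor}

\begin{proof}
Let $f(t)=\|T\|(B(p,t))>0$. For almost every $t<r/2$ we apply \eqref{e:slice} and Theorem~\ref{t:iso} to $T\res B(p,t)$. Either $f'(t)\ge cr^{s-1}$, or the filling is supported in $B(p,r)$. In the second case minimality gives $f(t)\le Cf'(t)^{s/(s-1)}$, that is, $(f^{1/s})'(t)\ge c$. One of the two cases occurs on a set of measure at least $r/4$, and we integrate over that set.
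\end{proof}

\section{Blow-up of low codimensional minimizers}

In this section we fix a positive integer $\ell$ and a unit simple covector $\xi$. We set $W_1=\ker\xi\subset H_1$ and $\W=W_1\oplus H_2$, and choose a horizontal complement $\V$ spanned by $V$, with $\xi(V)=1$. Then $\hat\nu(0)=\xi$ and $dw=\sigma\res\W$. Constants may depend on these choices. We write
\begin{gather*}
D_r=\W\cap B_r,\qquad\cC_r=\{wz:w\in D_r,\ z\in\V,\ |z|<1\},\\
\Exc(T,p,r)=r^{-s}\int_{B(p,r)}|\nu-\xi|^2\,d\|T\| .
\end{gather*}
Notice that $\cC_2\subset B_3$. A ball $B(p,r)$ is \emph{admissible} for an integer rectifiable current $T$ if $p\in\spt T$, $T$ is minimizing in the ball with $m\ge\ell$ almost everywhere in it, and
\[
\|T\|(B(p,r))\le(\ell+5^{-s})\beta r^s .
\]

\subsection{Lipschitz approximation}

\begin{lem}\label{l:flat}
Let $B_8$ be admissible for $T_j$ and let $\Exc(T_j,0,8)\to0$. Then $\|T_j\|\rightharpoonup\ell\,\sigma\res\W$ in $B_6$, and the supremum of $|v|$ on $\spt T_j\cap B_5$ tends to $0$. For fixed $r>0$ and large $j$, all the balls $B(p,r)\subset B_5$ centered on $\spt T_j$ are admissible.
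\end{lem}

\begin{proof}
Along a subsequence, $\|T_j\|\rightharpoonup\mu$ and $T_j\rightharpoonup[\xi]\mu$ in $B_8$. By Lemma~\ref{l:const}, $\mu=dw\otimes\kappa$. By \eqref{e:area}, the atoms of the slices $(T_j\res B_8)_w$ have weights $\pm m$, with the sign of $\nu_j(V)$. The set of $w$ for which some atom is negative has measure at most $C\Exc(T_j,0,8)$. Lemma~\ref{l:compact} thus shows that $\kappa(z+Q)\in\{0,\ell,\ell+1,\dots\}$ for almost every $z$ and every cube $Q$, as long as $w(z+Q)\subset B_8$ for some $w$. So $\mu$ is a locally finite sum of the measures $\sigma$ on cosets of $\W$, with integer weights at least $\ell$.

By Corollary~\ref{c:lower}, limits in $B_8$ of points of $\spt T_j$ belong to $\spt\mu$. In particular, $\W$ is one of the cosets. Another coset meeting $B_6$ would add at least $2^s\beta$ to $\mu(B_8)$, which the mass bound excludes. The same bound forces the weight of $\W$ to be $\ell$. All the assertions follow.
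\end{proof}

\begin{lem}\label{l:lip}
Given $\lambda\le\lambda_0$, there are $\eta>0$ and $C$ such that the following holds for every sequence as in Lemma~\ref{l:flat}. For large $j$ there is a $\lambda$-graph $G_j$, with $\sup|\phi_j|\to0$, such that
\[
\|T_j-\ell\cur{G_j}\|(\cC_2)\le C\,\|T_j\|\big(B_8\cap\{|\nu_j-\xi|>\eta\}\big).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{l:flat} and scaling, there is $\ep_1>0$ with the following property. If $B(p,r)$ is admissible for $T$ and $\Exc(T,p,r)\le\ep_1$, then $B(p,r/2)$ is admissible and $|v-v(p)|\le\lambda r/(4\sqrt k)$ on $\spt T\cap B(p,r/2)$.

Let $T=T_j$ with $j$ large, so that $B(p,1)$ is admissible for all $p\in\spt T\cap B_4$. Let $\mathcal G$ be the set of those $p$ with $\Exc(T,p,2^{-i})\le\ep_1$ for every $i\ge0$, and let $\mathcal N=\spt T\cap B_4\setminus\mathcal G$. For $p\in\mathcal G$ all the balls $B(p,2^{-i})$ are admissible, by induction. Hence $v$ is $\lambda/\sqrt k$-Lipschitz on $\mathcal G$; for points at distance at least $1/2$ we use the height bound of Lemma~\ref{l:flat}. So $\mathcal G$ lies in a $\lambda$-graph $G=G_j$ with $\sup|\phi_j|\to0$. By \eqref{e:density}, almost everywhere on $\mathcal G$ we have $m=\ell$ and, if $\ep_1$ is small, $\nu(V)>0$. Thus $T\res\mathcal G=\ell\cur G\res\mathcal G$, after removing from $\mathcal G$ the points outside the set that carries $T$.

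For $p\in\mathcal N$ let $r$ be the largest dyadic radius with $\Exc(T,p,r)>\ep_1$. For large $j$ we have $r\le1/8$, and both $B(p,r)$ and $B(p,8r)$ are admissible. Choose $\eta$ with $\eta^2(\ell+1)\beta=\ep_1/2$. Then
\[
\|T\|(B(p,5r))\le Cr^s\le C\,\|T\|\big(B(p,r)\cap\{|\nu-\xi|>\eta\}\big).
\]
By the $5r$-covering theorem, $\|T\|(\mathcal N)$ satisfies the required bound.

It remains to show that $|D_2\setminus\pi(\mathcal G)|\le C\|T\|(\mathcal N)$. We apply homotopy invariance to translates of the disc $\{z\in\V:|z|\le3/4\}$, whose boundaries miss $\spt T$. It shows that the integer $T_w(\{|z|<1\})$ is the same for almost all $w\in D_2$. By Lemma~\ref{l:flat} it equals $\ell$. Integrating over $D_2\setminus\pi(\mathcal G)$ gives the claim.
\end{proof}

\subsection{Calculus on intrinsic graphs}

Let $(X_i)$ be a basis of $W_1$, and write $\nabla u=(X_iu)_i$ for functions on $\W$. Let $G$ be a $\lambda_0$-graph and $A=A_\phi$. For a smooth function $f$ on $\H^n$, its tangential derivatives on $G$ are $\nabla^G_if=d_Hf(X_i+AX_i)$. If $\zeta$ is smooth on $\W$, then $\zeta\circ\pi$ is constant along the cosets of $\V$. Since $zXz^{-1}=X+\omega(z,X)Z$, we get
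\begin{equation}\label{e:chain}
\nabla_i^G(\zeta\circ\pi)\circ\Phi=\nabla_i^\phi\zeta,\qquad\text{where }\nabla^\phi_i=X_i+\omega(\phi,X_i)Z .
\end{equation}
By Lemma~\ref{l:const} there are primitive vectors $\Pi_i$ with $\Pi_i\res[\xi]=X_i$. As $\Pi_i\res[\hat\nu(A)]$ lies in $\ker\hat\nu(A)$, it equals $\sum_lb_{il}(A)(X_l+AX_l)$, where $b$ is a polynomial matrix and $b(0)$ is the identity. Lemma~\ref{l:graphs} and \eqref{e:div} yield
\begin{equation}\label{e:ibp}
\int\sum_lb_{il}(A)\,\nabla^G_l\Psi\,d\fm=0
\end{equation}
for every $i$ and every smooth $\Psi$ whose support meets $G$ in a compact set.

The next lemma combines a pointwise inequality in the style of Haj{\l}asz \cite{Haj} with an extension of Whitney type. The pointwise Lipschitz constant is denoted by $\lip$.

\begin{lem}\label{l:poincare}
There are $\lambda_1\in(0,\lambda_0]$ and $C$ with the following property. Let $G$ be a $\lambda_1$-graph, $f\in C^\infty_c(\H^n,\V)$ and
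\[
\cM(p)=\sup_{r>0}r^{-s}\int_{B(p,r)}|\nabla^Gf|\,d\fm\qquad\text{for }p\in G .
\]
Then
\begin{equation}\label{e:haj}
|f(p)-f(p')|\le Cd(p,p')\,(\cM(p)+\cM(p'))\qquad\text{for }p,p'\in G .
\end{equation}
Moreover $f|_G$ has an extension $\tilde f$ to $\H^n$ with $|\tilde f|\le\sup_G|f|$ and $\mathrm{Lip}(\tilde f)\le C\sup\cM$, such that
\begin{equation}\label{e:ext}
|\tilde f(pz)-f(p)|\le C|z|\,\cM(p),\qquad\lip\tilde f(pz)\le C\cM(p)
\end{equation}
for all $p\in G$ and $z\in\V\setminus\{0\}$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{e:poinc}
\cM^\sharp(p):=\sup_{r>0}r^{-s-1}\int_{B(p,r)}|f-f(p)|\,d\fm\le C\cM(p).
\end{equation}
By translation we may take $p=0$. Let $f_0=|f-f(0)|$. Fix $0\le\psi\in C_c^\infty(\W)$ with $\psi\ge1$ on $\pi(B_1)$, and set $\psi_r=r^{-s}\psi\circ\delta_{1/r}$. The function $\psi_1-\psi_{1/2}$ has zero mean, so it is the Euclidean divergence of a compactly supported smooth field. Since $Z$ is a commutator of elements of $W_1$, we can rewrite it as $\sum X_i\zeta_i$ with $\zeta_i\in C^\infty_c(\W)$. On the supports of the $\zeta_i$ we have $|\phi|+|A|\le C\lambda_1$, so $\sum_lb_{il}(A)\nabla^\phi_l\zeta_i=X_i\zeta_i+O(\lambda_1)$. We use \eqref{e:ibp} with $\Psi=(f_0^2+\epsilon)^{1/2}\,\zeta_i\circ\pi$, sum over $i$ and let $\epsilon\to0$. This gives
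\[
\Big|\int(\psi_1-\psi_{1/2})\circ\pi\;f_0\,d\fm\Big|\le C\int_{B_C}(|\nabla^Gf|+\lambda_1f_0)\,d\fm .
\]
After scaling, the integral with $\psi_r-\psi_{r/2}$ is bounded by $Cr(\cM(0)+\lambda_1\cM^\sharp(0))$. Summing over the radii $2^{-i}r$ and using $f_0(0)=0$, we find $\cM^\sharp(0)\le C\cM(0)+C\lambda_1\cM^\sharp(0)$. As $f$ is Lipschitz, $\cM^\sharp(0)$ is finite, and \eqref{e:poinc} follows for small $\lambda_1$. Averaging $|f(p)-f(q)|+|f(q)-f(p')|$ over $q\in G\cap B(p,d(p,p'))$ gives \eqref{e:haj}.

For $x\notin G$, let $\tilde f(x)$ be the mean of $f$ with respect to the measure
\[
\big(2\dist(x,G)-d(x,q)\big)^+\,d\fm(q).
\]
If $x=pz$, then by \eqref{e:ahlfors} this measure has mass comparable to $|z|^{s+1}$, and it is concentrated on $B(p,3|z|)$. Its density is $3$-Lipschitz in $x$. Thus \eqref{e:poinc} gives both estimates in \eqref{e:ext}. If $d(x,x')\le c\dist(x,G)$, the Lipschitz bound between $x$ and $x'$ follows by integrating $\lip\tilde f$ along a Carnot--Carath\'eodory geodesic. Otherwise it follows from \eqref{e:ahlfors}, \eqref{e:haj} and the first estimate in \eqref{e:ext}.
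\end{proof}

Let $\Theta$ be the calibration of $\xi$ given by Lemma~\ref{l:calib}. For $R=\tau\mu$ of finite mass we set
\[
\cE(R)=\int(1-\tau(\Theta))\,d\mu,\qquad F(A)=|\hat\nu(A)|-\hat\nu(A)(\Theta).
\]
The functional $\cE$ is subadditive and at most $2\bM$. On integer rectifiable currents it dominates $c\int|\nu-\xi|^2d\mu$, and on a piece of a graph it equals $\int F(A)\,dw$. The function $F$ is smooth, $F(0)=0$, and $F(A)\ge c|A|^2$ near $0$. Hence $DF(0)=0$, and the quadratic form $q=\frac12D^2F(0)$ is positive definite. We write $\partial_l$ for the gradient with respect to the variable $AX_l\in\V$, and define
\[
Lu=-\sum_lX_l\big(\partial_lq(\nabla u)\big).
\]

\begin{lem}\label{l:linear}
If $u\in L^2(D_{1/2})$ and $Lu\in W^{i,2}(D_{1/2})$, then
\[
\|u\|_{W^{i,2}(D_{1/4})}\le C_i\big(\|u\|_{L^2(D_{1/2})}+\|Lu\|_{W^{i,2}(D_{1/2})}\big),
\]
where the Sobolev norms are Euclidean.
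\end{lem}

\begin{proof}
This subelliptic estimate is well known, and we recall the argument. By mollification we may take $u$ smooth. Since $q$ is positive definite, Caccioppoli's inequality bounds $\|\nabla u\|$ in $L^2$ on smaller discs. Let $\chi$ be a cut-off function, and take the norms below on its support. As $Z$ commutes with $L$, the same inequality gives $\|\chi^2\nabla Zu\|\le C(\|\chi Zu\|+\|ZLu\|)$. Writing one factor $Zu$ as a commutator and integrating by parts,
\[
\|\chi Zu\|^2\le C\big(\|\chi^2\nabla Zu\|+\|\chi Zu\|\big)\|\nabla u\| .
\]
These two estimates prove the case $i=1$. Right invariant fields commute with $L$, so the general case follows by induction.
\end{proof}

Let now $P:\W\to\V$ be smooth and small in $C^2(\overline{D_2})$. Its graph is the zero set of $h_P=v-P\circ\pi$, and its intrinsic gradient is given by $A_PX_l=\nabla^P_lP$. Let $\nu_P(p)$ be the normalization of $\hat\nu(A_P(\pi(p)))$. On a $\lambda_0$-graph $G$, formula \eqref{e:chain} gives
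\begin{equation}\label{e:hP}
h_P=\phi-P,\qquad\nabla^G_lh_P=(A-A_P)X_l-\omega(\phi-P,X_l)\,ZP .
\end{equation}
For $\zeta_i\in C^\infty_c(D_2,\V)$ we insert $\Psi=\ban{\zeta_i\circ\pi,h_P}$ in \eqref{e:ibp} and sum over $i$. Replacing $b(A)$ by $b(A_P)$ and $\nabla^\phi$ by $\nabla^P$ produces a quadratic error, so
\begin{multline}\label{e:lin}
\Big|\int\sum_{i,l}b_{il}(A_P)\Big(\ban{\zeta_i,(A-A_P)X_l-\omega(\phi-P,X_l)ZP}+\ban{\nabla^P_l\zeta_i,\phi-P}\Big)dw\Big|\\
\le C\|\zeta\|_{C^1}\int_{D_2}\big(|A-A_P|^2+|\phi-P|^2\big)\,dw .
\end{multline}
For small $A$ define $n_i(A)\in\V$ by $\sum_ib_{il}(A)n_i(A)=\partial_lF(A)$, and define $\cH(P):\overline{D_2}\to\V$ by
\[
\ban{\cH(P),z}=\sum_{i,l}b_{il}(A_P)\Big(\omega(z,X_l)\ban{n_i(A_P),ZP}-\ban{\nabla_l^P(n_i(A_P)),z}\Big).
\]
This operator plays the role of the mean curvature. It vanishes at $P=0$, where its linearization is $L$. For $P_r=r^{-1}P\circ\delta_r$ we have
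\begin{equation}\label{e:scaleH}
A_{P_r}=A_P\circ\delta_r,\qquad\cH(P_r)=r\,\cH(P)\circ\delta_r .
\end{equation}

\subsection{Decay of the excess}

Fix an integer $N\ge2$ and let $J=N+n+3$. Let $\mathcal P$ be the space of polynomials $\W\to\V$ of homogeneous degree at most $N$, where the variable $t$ has degree two. Let $|P|$ be the sum of the norms of the coefficients of $P$. We define
\[
\cD(T,P)^2=\int_{B_8}\big(|\nu-\nu_P|^2+|h_P|^2\big)\,d\|T\|+\|\cH(P)\|^2_{C^J(\overline{D_2})} .
\]

\begin{teo}[Excess decay]\label{t:decay}
There is $C_0$ such that for every sufficiently small $\rho>0$ there is $\ep_0>0$ with the following property. If $B_8$ is admissible for $T$, $P\in\mathcal P$ and $|P|+\cD(T,P)\le\ep_0$, then $B_8$ is admissible for $T_{0,\rho}$, and there is $P'\in\mathcal P$ such that
\[
|P'-P|\le C_0\,\cD(T,P),\qquad\cD(T_{0,\rho},P'_\rho)\le C_0\,\rho^N\,\cD(T,P).
\]
\end{teo}

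\begin{proof}
Let $B_8$ be admissible for $T_j$, and let $P_j\to0$ and $\ep_j=\cD(T_j,P_j)\to0$. It is enough to prove the conclusion along a subsequence, with a constant $C_0$ independent of $\rho$ and of the sequence. Since $\Exc(T_j,0,8)\to0$, Lemma~\ref{l:flat} gives the admissibility. If $\ep_j=0$ we can take $P'=P_j$, so we assume $\ep_j>0$.

Fix a small $\lambda\le\lambda_1$, depending only on the data of this section, and let $G_j$ be the graph given by Lemma~\ref{l:lip}. Write $A_j=A_{\phi_j}$ and $\bar A_j=A_{P_j}$. As $\nu_{P_j}\to\xi$ uniformly on $B_8$, we have
\begin{equation}\label{e:diff}
\|T_j-\ell\cur{G_j}\|(\cC_2)\le C\ep_j^2 .
\end{equation}
Let $K_j$ be the set of $w\in D_2$ such that $T_j$ and $\ell\cur{G_j}$ have the same multiplicity and normal at $\Phi_j(w)$, and let $S_j=T_j\res(\cC_2\setminus\Phi_j(K_j))$. We set
\[
u_j=\frac{\phi_j-P_j}{\ep_j},\qquad a_j=\frac{A_j-\bar A_j}{\ep_j}.
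\]
From \eqref{e:diff} and the definition of $\cD$,
\begin{equation}\label{e:bounds}
|D_2\setminus K_j|+\bM(S_j)\le C\ep_j^2,\qquad\|u_j\|_{L^2(D_2)}+\|a_j\|_{L^2(D_2)}\le C .
\end{equation}
Let $f_j=\chi_0h_{P_j}$, where $\chi_0\in C_c^\infty(\cC_2)$ equals $1$ on $\cC_{3/2}\cap\{|v|\le1/2\}$. Let $\tilde f_j$ be the extension given by Lemma~\ref{l:poincare} on $G_j$, and let $\ep_j\cM_j(w)$ be the value of the corresponding maximal function at $\Phi_j(w)$. By \eqref{e:hP}, \eqref{e:ahlfors} and the maximal theorem, $\|\cM_j\|_{L^2(\W)}\le C$. For large $j$ we also have $\mathrm{Lip}(\tilde f_j)\le C\lambda$, with $C$ independent of $\lambda$, and $\sup|\tilde f_j|\to0$. Passing to a subsequence, $\cM_j^2\,dw$ converges weakly to a finite measure $\varpi$, and $\cH(P_j)/\ep_j\to H$ in $C^{J-1}(\overline{D_2})$.

\medskip
\textbf{Claim 1.} Along a subsequence, $u_j\to u$ and $a_j\rightharpoonup\nabla u$ in $L^2(D_1)$.

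By \eqref{e:haj}, for $w,w'\in D_{3/2}$,
\[
|u_j(w)-u_j(w')|\le C\big(d(w,w')+2\sup|\phi_j|\big)\big(\cM_j(w)+\cM_j(w')\big).
\]
So $u_j$ differs from its average over $wD_r$ by at most $Cr+o(1)$ in $L^2(D_1)$. The averaging operator is compact for each small $r$, hence a subsequence of $u_j$ converges. Now we divide \eqref{e:lin} by $\ep_j$, with $\zeta$ fixed. In the limit we see that every weak limit of $a_j$ equals $\nabla u$.

\medskip
We fix $t\in(1/2,1)$ with $\varpi(\partial D_t)=0$. Let $\vartheta>0$ satisfy $t+2\vartheta<1$, let $O$ be the closure of $D_{t+2\vartheta}\setminus D_t$, and let $\chi\in C_c^\infty(D_{t+\vartheta},[0,1])$ equal $1$ on $D_t$.

\medskip
\textbf{Claim 2.} Let $y\in C^\infty_c(\W,\V)$. For large $j$ there is a $\lambda_0$-graph $G_j'$ whose parametrization $\phi_j'$ equals $P_j+\ep_jy$ on $D_t$ and $\phi_j$ outside $D_{t+\vartheta}$, and such that
\begin{gather}
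\ep_j^{-1}(\phi_j'-\phi_j)\to\chi\,(y-u)\quad\text{in }L^2(D_1),\label{e:comp1}\\
\limsup_{j\to\infty}\ep_j^{-2}\int_O|A_j'-\bar A_j|^2\le C\varpi(O)+C\int_O|\nabla y|^2+C_\chi\int_O|y-u|^2,\label{e:comp2}
\end{gather}
where $A'_j=A_{\phi'_j}$.

Consider the function
\[
g_j=(1-\chi\circ\pi)\tilde f_j+\ep_j\,(\chi y)\circ\pi .
\]
For $w\in D_{3/2}$, let $\phi'_j(w)$ be the fixed point of the contraction $z\mapsto P_j(w)+g_j(wz)$ of $\V$. Where $\chi=1$ it is $P_j+\ep_jy$. Where $\chi=0$ it is $\phi_j$, because $\tilde f_j=h_{P_j}$ on $G_j\cap\cC_{3/2}$. We set $\phi_j'=\phi_j$ outside $D_{3/2}$, so that $\sup|\phi_j'|\to0$. For large $j$ the function $P_j\circ\pi+g_j$ is $C\lambda$-Lipschitz on $\cC_2$, and it equals $v$ on $G'_j\cap\cC_{3/2}$. Outside $\cC_1$ the graph $G'_j$ agrees with $G_j$. The remaining pairs of points are at distance at least $1/4$, and $v\to0$ uniformly on $G'_j$. Thus $G_j'$ is a $C\lambda$-graph, hence a $\lambda_0$-graph if $\lambda$ is small.

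Write $p'=\Phi_j'(w)$. The first estimate in \eqref{e:ext} gives
\begin{equation}\label{e:close}
|\ep_j^{-1}\tilde f_j(p')-u_j(w)|\le C|\phi_j'(w)-\phi_j(w)|\,\cM_j(w),
\end{equation}
which tends to $0$ in $L^2(D_1)$. This proves \eqref{e:comp1}. Next, $h_{P_j}=g_j$ on $G'_j\cap\cC_{3/2}$. By Theorem~\ref{t:vit}, it follows that $|\nabla^{G_j'}h_{P_j}|\le C\lip g_j$ almost everywhere there. If $p'\notin G_j$, the second estimate in \eqref{e:ext} then yields
\[
\ep_j^{-1}|\nabla^{G'_j}h_{P_j}(p')|\le C\cM_j(w)+C|\nabla y(w)|+C_\chi\,|\ep_j^{-1}\tilde f_j(p')-y(w)|+o(1).
\]
At almost every point of $G_j'\cap G_j$ the two graphs have the same tangent subgroup. There the left-hand side is at most $C\cM_j(w)$, by Lebesgue's differentiation theorem. Now \eqref{e:comp2} follows from \eqref{e:hP}, \eqref{e:close} and Claim~1, since $ZP_j\to0$.

\medskip
We subtract from $F$ its affine approximation at $\bar A_j(w)$, and set
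\[
F_j(A)=F(A)-F(\bar A_j)-DF(\bar A_j)(A-\bar A_j).
\]
Then $F_j(A_j')\le C|A_j'-\bar A_j|^2$. For small $\lambda$ we also have $F_j(A_j)\ge c\,\ep_j^2|a_j|^2$, as $F$ is uniformly convex near $0$.

\medskip
\textbf{Claim 3.} For every $\varphi\in C^\infty_c(D_t,\V)$,
\begin{equation}\label{e:limsup}
\limsup_{j\to\infty}\ep_j^{-2}\Big(\int_{K_j\cap D_t}F_j(A_j)+\frac1\ell\,\cE(S_j\res\cC_t)\Big)\le\int_{D_t}q(\nabla u+\nabla\varphi)+\ban{H,\varphi} .
\end{equation}

By \eqref{e:slice} and \eqref{e:diff}, there is $t_j\in(t+\vartheta,t+2\vartheta)$ such that the boundary of $(T_j-\ell\cur{G_j})\res\cC_{t_j}$ has mass at most $C\ep_j^2/\vartheta$. Here we use that $v\to0$ on the supports. Theorem~\ref{t:iso} provides an integer rectifiable current $R_j$ with the same boundary, supported in $\cC_2$, and with
\[
\bM(R_j)\le C(\ep_j^2/\vartheta)^{s/(s-1)}=o(\ep_j^2).
\]
Since $\cur{G_j'}-\cur{G_j}$ is a cycle supported in $\cC_{t_j}$, the currents $T_j\res\cC_{t_j}$ and $\ell\cur{G_j'}\res\cC_{t_j}+R_j$ have the same boundary. By minimality and \eqref{e:null}, the value of $\cE$ on the first is at most its value on the second. Thus
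\[
\int_{K_j\cap D_{t_j}}F(A_j)+\frac1\ell\,\cE(S_j\res\cC_{t_j})\le\int_{D_{t_j}}F(A'_j)+o(\ep_j^2).
\]
The function $F(A_j)-F_j(A_j)$ tends to $0$ uniformly, so its integral over $D_{t_j}\setminus K_j$ is $o(\ep_j^2)$. Subtracting its integral over $D_{t_j}$ from both sides and discarding nonnegative terms, we obtain
\begin{equation}\label{e:ineq}
\int_{K_j\cap D_t}F_j(A_j)+\frac1\ell\,\cE(S_j\res\cC_t)\le\int_{D_{t_j}}F_j(A_j')+\int_{D_1}DF(\bar A_j)(A_j'-A_j)+o(\ep_j^2).
\end{equation}
Let $\chi_1\in C_c^\infty(D_2)$ equal $1$ on $D_1$. We apply \eqref{e:lin} to both $G'_j$ and $G_j$, with $\zeta_i=\chi_1n_i(\bar A_j)$, and subtract. These functions $\zeta_i$ tend to $0$ in $C^1$, so by \eqref{e:bounds} and Claim~2,
\[
\int_{D_1}DF(\bar A_j)(A_j'-A_j)=\int_{D_1}\ban{\cH(P_j),\phi_j'-\phi_j}+o(\ep_j^2).
\]
On $D_t$ we have $(A_j'-\bar A_j)/\ep_j\to\nabla y$ uniformly. By \eqref{e:ineq} and Claim~2, the left-hand side of \eqref{e:limsup} is therefore at most
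\[
\int_{D_t}q(\nabla y)+\int\chi\ban{H,y-u}+C\varpi(O)+C\int_O|\nabla y|^2+C_\chi\int_O|y-u|^2 .
\]
By mollification, we let $y\to u+\varphi$ and $\nabla y\to\nabla u+\nabla\varphi$ in $L^2(D_{t+2\vartheta})$. The last term disappears. Letting $\vartheta\to0$ proves Claim~3.

\medskip
Let $K_j'=K_j\cap D_t\cap\{|a_j|\le\ep_j^{-1/2}\}$. By \eqref{e:bounds}, $|D_t\setminus K'_j|\to0$, so $\mathbf 1_{K_j'}a_j\rightharpoonup\nabla u$ in $L^2(D_t)$. On $K'_j$ we have $F_j(A_j)=(1+o(1))\ep_j^2q(a_j)$ uniformly, hence
\[
\liminf_{j\to\infty}\ep_j^{-2}\int_{K_j'}F_j(A_j)\ge\int_{D_t}q(\nabla u).
\]
Comparing with Claim~3, we see that $\varphi=0$ minimizes the right-hand side of \eqref{e:limsup}. Therefore $Lu=-H$ in $D_t$. Claim~3 with $\varphi=0$ shows moreover that $\int_{K'_j}q(a_j)\to\int_{D_t}q(\nabla u)$, and that the other nonnegative terms on its left-hand side tend to $0$. Since $q$ is positive definite,
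\begin{equation}\label{e:strong}
\int_{K_j\cap D_t}|a_j-\nabla u|^2\to0,\qquad\int_{\cC_t}|\nu_j-\xi|^2\,d\|S_j\|=o(\ep_j^2).
\end{equation}

By Lemma~\ref{l:linear} and the Sobolev embedding, $\|u\|_{C^{N+1}(D_{1/4})}\le C$. Let $U\in\mathcal P$ be the sum of the Taylor monomials of $u$ at $0$ of homogeneous degree at most $N$. Then $|U|\le C$, and on $D_{1/4}$
\[
|u-U|\le C\|w\|^{N+1},\qquad|\nabla(u-U)|\le C\|w\|^N,\qquad|L(u-U)|\le C\|w\|^{N-1}.
\]
We take $P'_j=P_j+\ep_jU$, so that $(A_{P_j'}-\bar A_j)/\ep_j\to\nabla U$. Let $\rho$ be so small that $B_{8\rho}\subset\cC_{C\rho}\subset\cC_{1/4}$. We estimate
\[
\rho^{-s}\int_{B_{8\rho}}\big(|\nu_j-\nu_{P_j'}|^2+\rho^{-2}|h_{P'_j}|^2\big)\,d\|T_j\| .
\]
By Claim~1 and \eqref{e:strong}, the contribution of $\Phi_j(K_j)$ is at most $(C\rho^{2N}+o(1))\ep_j^2$. The contribution of $S_j$ is $o(\ep_j^2)$ by \eqref{e:bounds} and \eqref{e:strong}, because $|\nu_{P_j'}-\xi|+|h_{P_j'}|\to0$ uniformly on its support.

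Finally, the functions $\cH(P_j')/\ep_j$ are bounded by $C$ in $C^J(\overline{D_2})$ and converge in $C^{J-1}$ to $H+LU$, which equals $L(U-u)$ near $0$. So their Taylor coefficients at $0$ of homogeneous degree at most $N-2$ tend to $0$. Taylor's formula and \eqref{e:scaleH} give
\[
\|\cH((P'_j)_\rho)\|_{C^J(\overline{D_2})}\le(C\rho^N+o(1))\,\ep_j .
\]
The constants $C$ depend neither on $\rho$ nor on the sequence, and the proof is complete.
\end{proof}

\section{Regularity, existence and some special cases}

We now deduce the theorems stated in the introduction, and then discuss $\H$-regular surfaces and the codimension $n$.

\begin{proof}[Proof of Theorem~\ref{t:eps}]
We first fix $\xi$ and $N$, set $\alpha=2/(s+2)$, and prove the following statement.

\smallskip
$(*)$ \emph{If $B_8$ is admissible for $T$ and $\Exc(T,0,8)$ is small enough, then near the origin $T=\ell\cur G$, where $\phi$ is of class $C^i$ for every $i<\alpha(N-1)/2$.}
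\smallskip

Suppose that $B_8$ is admissible for a current $T'$, that the nonconstant coefficients of $P\in\mathcal P$ are bounded by $1$, and that $\cD(T',P)\le1$. Then $h_P$ is $C$-Lipschitz on $B_8$, and Corollary~\ref{c:lower} gives
\begin{equation}\label{e:sup}
|P(0)|\le\sup_{\spt T'\cap B_4}|h_P|\le C\,\cD(T',P)^\alpha .
\end{equation}
Choose $\rho$ in Theorem~\ref{t:decay} with $C_0\rho^{1/2}\le1$. Let $p\in\spt T\cap B_4$ and $T^i=T_{p,\rho^i/8}$. By Lemma~\ref{l:flat}, $B_8$ is admissible for $T^0$, and $\cD_0=\cD(T^0,0)$ is as small as we wish, uniformly in $p$. Starting from $P^0=0$, we iterate Theorem~\ref{t:decay} with $P^{i+1}=((P^i)')_\rho$, and obtain
\[
\cD_i:=\cD(T^i,P^i)\le\rho^{i(N-1/2)}\cD_0 .
\]
The smallness assumption persists. Indeed, rescaling does not increase the nonconstant coefficients, so those of $P^i$ are bounded by $C_0\sum_{l<i}\cD_l\le C\cD_0$, while \eqref{e:sup} bounds the constant one.

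In particular, $\Exc(T,p,\rho^i)$ is as small as we wish, uniformly in $i$ and $p$. By \eqref{e:density}, $|\nu-\xi|\le\eta$ almost everywhere in $B_4$, where $\eta$ is given by Lemma~\ref{l:lip} for $\lambda=\lambda_0$. That lemma, applied to $T_{0,1/2}$, shows that $T=\ell\cur G$ near the origin, for a $\lambda_0$-graph $G$.

Undoing the rescalings, the coefficients of homogeneous degree $e\le N$ change at step $i$ by at most $C\rho^{i(N+1/2-e)}$. So the polynomials $(P^i)_{8\rho^{-i}}$ converge to some $P^{(p)}\in\mathcal P$ with $|P^{(p)}|\le C$, and by \eqref{e:sup}
\[
|h_{P^{(p)}}(p^{-1}p')|\le Cd(p,p')^{\alpha(N-1)}\qquad\text{for }p'\in\spt T\cap B(p,1/2).
\]
Let $p=\Phi(w_0)$ and $p'=\Phi(w)$ be near the origin. Then $d(p,p')\le C\|\pi(p^{-1}w)\|\le C|w-w_0|^{1/2}$, so
\[
\big|\phi(w)-\phi(w_0)-P^{(p)}(\pi(p^{-1}w))\big|\le C|w-w_0|^{\alpha(N-1)/2}.
\]
The map $w\mapsto\pi(p^{-1}w)$ is affine. Hence $\phi$ is approximated to this order at every point $w_0$ by a Euclidean polynomial, with uniformly bounded coefficients and constants. The converse of Taylor's theorem, \cite{Cam}, gives $(*)$.

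We apply $(*)$ first with a fixed $N$ such that $\alpha(N-1)>2$. Then $G$ is a $C^1$ submanifold near the origin. It has no characteristic points there, since it is transversal to the cosets of $\V$. At each of its points, small balls are admissible and the excess with respect to the normal at that point tends to $0$. So $(*)$ applies again at every point, with this normal in place of $\xi$ and with any $N$. Thus $G$ is of class $C^\infty$ near the origin.

By Lemma~\ref{l:flat}, every point of $\spt T\cap B_4$ is the center of an admissible ball of radius $1$ with small excess, hence it is regular. After scaling, this proves the theorem with $\ep$ depending on $\xi$. Under the mass bound, the excess with respect to $\xi'$ is at most twice the excess with respect to $\xi$ plus $C|\xi-\xi'|^2$. The compactness of the set of unit simple covectors then makes $\ep$ independent of $\xi$.
\end{proof}

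\begin{proof}[Proof of Theorem~\ref{t:partial}]
The regular set is relatively open by definition. Let $U\subset\Omega$ be an open set meeting $\spt T$, and let $\ell$ be the essential minimum of $m$ on $U$. By \eqref{e:density}, at almost every point $p\in U$ with $m(p)=\ell$ the assumptions of Theorem~\ref{t:eps} hold for $\xi=\nu(p)$ and small $r$. So $U$ contains regular points. With $\ell=1$, the same argument applies at almost every point of multiplicity one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plateau}]
We minimize the mass in $\{T\in\cI:d_cT=d_cT_0\}$, which contains all the integer rectifiable competitors by Lemma~\ref{l:graphs}. A minimizing sequence $T_j$ has a weakly convergent subsequence. Lemma~\ref{l:compact}, applied to the cycles $T_j-T_0$, shows that the limit $T=\tau\mu$ belongs to $\cI$. By lower semicontinuity $T$ has least mass, so it is minimizing in $\H^n\setminus K$. Since its mass is finite, Corollary~\ref{c:lower} implies that its support is compact. By Lemma~\ref{l:slices}(3) and Theorem~\ref{t:partial}, it only remains to show that $\mu$ is concentrated on a rectifiable set.

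As $\mu\ll\cS^s$, we have $\mu(K)=0$, and the upper $s$-density of $\mu$ is finite almost everywhere. Together with Corollary~\ref{c:lower}, this makes Lebesgue's differentiation theorem available for $\mu$, \cite[2.8.17, 2.9.8]{Fed}.

Fix a factorization $\W\V$. For a dyadic cube $Q_0\subset\V$ and an integer $\ell\ne0$, let $E$ be the set of points $wz$ such that $z\in Q_0$ and $T_w\res Q_0$ is a single atom of weight $\ell$. By Lemma~\ref{l:slices}(2), these countably many sets cover $\mu$-almost all of $\{\tau(V)\ne0\}$, and $I_Q(T\res E)$ takes only the values $0$ and $\ell$, for every cube $Q\subset\V$.

Let $p\in\spt T\setminus K$ be a density point of such a set $E$ and a Lebesgue point of $\tau$, with $\tau(p)(V)\ne0$ and finite upper density. Every sequence $r_j\to0$ has a subsequence along which both $T_{p,r_j}$ and $(T\res E)_{p,r_j}$ converge to a cycle $\tau(p)\mu_\infty$, and their difference tends to $0$ locally in mass. By Lemma~\ref{l:compact} and \eqref{e:I}, the intersection numbers of the limit with the cubes of $\V$ take only the values $0$ and $\ell$. By Lemma~\ref{l:const}, $\tau(p)(V)\mu_\infty=dw\otimes\kappa$ with respect to a factorization $\W_p\V$, where $\W_p$ depends only on $\tau(p)$. The measure $\kappa$ has constant sign, and $\kappa(z+Q)\in\{0,\ell\}$ for every cube $Q$ and almost every $z$. So it is supported at a single point. By Corollary~\ref{c:lower}, the limits of points of $\spt T_{p,r_j}$ belong to $\spt\mu_\infty$. In particular $0\in\spt\mu_\infty$, hence $\spt\mu_\infty=\W_p$. We conclude that the homogeneous tangent cone of $\spt T$ at $p$ is contained in $\W_p$.

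Using finitely many vectors $V$, we obtain such a subgroup $\W_p$ at $\mu$-almost every $p$. By compactness there are finitely many factorizations such that on each $\W_p$ one of their projections $v$ satisfies $|v|\le\lambda_0\|\cdot\|/(2\sqrt k)$. For that projection and some integer $i$,
\[
|v(p')-v(p)|\le\frac{\lambda_0}{\sqrt k}\,d(p,p')\qquad\text{for all }p'\in\spt T\cap B(p,1/i).
\]
A set of diameter less than $1/i$ made of points with the same $v$ and $i$ lies in a $\lambda_0$-graph. So $\mu$ is concentrated on countably many such graphs, which are rectifiable by Theorem~\ref{t:vit}.
\end{proof}

For the surfaces considered in \cite{CM} there is no singular set.

\begin{cor}\label{c:Hreg}
Let $\Sigma$ be an oriented $\H$-regular surface of codimension $k<n$, relatively closed in $\Omega$, whose current is minimizing in $\Omega$. Then $\Sigma$ is a $C^\infty$ submanifold.
\end{cor}

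\begin{proof}
The normal is continuous and $\sigma\res\Sigma$ has density $\beta$ at every point of $\Sigma$. So Theorem~\ref{t:eps} applies at every point, with $\ell=1$.
\end{proof}

The last result extends to all $n$ a known example in $\H^1$, see \cite{Pau}, \cite{CHY}, \cite{Rit}.

\begin{prop}\label{p:sharp}
For every $n\ge1$ there is an $\H$-regular surface of codimension $n$ that is minimizing in a half-space, has constant normal, and is of class $C^2$ near none of its points.
\end{prop}

\begin{proof}
Let $g\in C^1(\R)$ satisfy $|g'|\le1$, with $g'$ nowhere differentiable. Let $f=g(x_1)+\frac12x_1y_1-t$, and in $\Omega=\{y_1>1\}$ consider
\[
\Sigma=\{f=x_2=\dots=x_n=0\}.
\]
This is a relatively closed $C^1$ submanifold that is nowhere $C^2$. Its current $T$ is a cycle in $\Omega$, by Stokes' theorem. On $\Sigma$ we have
\[
d_Hf\wedge dx_2\wedge\dots\wedge dx_n=(y_1+g'(x_1))\,dx_1\wedge\dots\wedge dx_n,
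\]
so $\Sigma$ is $\H$-regular with normal $\xi=dx_1\wedge\dots\wedge dx_n$. The unit $n$-vector $\Theta$ dual to $\xi$ is isotropic, hence primitive. For $E$ and $R=\tau\mu$ as in Definition~\ref{d:min}, formula \eqref{e:null} gives $\bM(T\res E)=\int\tau(\Theta)\,d\mu\le\bM(R)$.
\end{proof}

\begin{Remark}
Singular points do occur for $k<n$. Let $k=2$, and orient the subgroups $\{x_1=y_1=0\}$ and $\{x_2=y_2=0\}$ by the normals $dx_1\wedge dy_1$ and $-dx_2\wedge dy_2$. The vector dual to the sum of these normals is primitive, and by \eqref{e:wirt} it calibrates both subgroups. So the sum of the two currents is minimizing in $\H^n$, and it is singular along their intersection.
\end{Remark}

\begin{Remark}
By \cite[Theorem~1.3]{CM}, on rectifiable sets the spherical measure of any multiradial distance is a constant multiple of $\sigma$. All the results of this paper therefore hold for these distances as well.
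\end{Remark}

\end{document}
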